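# Decoupling on the space of lattices: the circle problem, Heisenberg manifolds and the Riemann zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error terms in the circle and divisor problems are $O(X^{1233/3980+\varepsilon})$, with the corresponding bound in Weyl's law for Heisenberg manifolds. We also prove that $\zeta(\frac12+it)\ll t^{3/20+\varepsilon}$. Both results come from iterating decoupling for the moment curve on the space of affine lattices, using the invariance of Haar measure at every scale.

## 1. Introduction

Let $P(X)$ and $\Delta(X)$ be the error terms in the asymptotic formulas for $\sum_{n\le X}r(n)$ and $\sum_{n\le X}d(n)$. Let $R(t)$ be the remainder in Weyl's law for the $(2l+1)$-dimensional Heisenberg manifold $(H_l/\Gamma,g_l)$ studied by Zhai [Z]. The central conjecture in all three problems is that
$$P(X),\ \Delta(X)\ll X^{\vartheta+\varepsilon},\qquad R(t)\ll t^{\,l-1/2+\vartheta+\varepsilon}\tag{1}$$
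hold with $\vartheta=1/4$. The most recent exponents for the circle problem are as follows.

| Authors | $\vartheta$ |
|---|---|
| Iwaniec–Mozzochi [IM], 1988 | $7/22=0.31818\ldots$ |
| Huxley [H], 2003 | $131/416=0.31490\ldots$ |
| Li–Yang [LY], 2023 | $0.31448\ldots$ |
| Cen–Gao–Zhang–Zhang [CGZZ], 2026 | $209/670=0.31194\ldots$ |
| Wang [W], 2026 | $293/940=0.31170\ldots$ |

The same exponents hold for $\Delta$. For $R$, Huxley's exponent is recorded in [Z, (1.9)].

**Theorem 1.** *The three bounds* (1) *hold with $\vartheta=1233/3980=0.30979\ldots$.*

The method also applies to the Lindelöf problem. There Bombieri and Iwaniec [BI] lowered the classical exponent $1/6$ to $9/56$. The best previous exponent is Bourgain's $13/84=0.15476\ldots$ [B].

**Theorem 2.** *For $t\ge2$ we have $\zeta(\frac12+it)\ll_\varepsilon t^{3/20+\varepsilon}$.*

Inserting Theorem 1 in [Z, (5.12)–(5.13)] gives $\int_1^T|R|^A\ll T^{1+A(l-1/4)+\varepsilon}$ for $0\le A\le 8\vartheta/(4\vartheta-1)=1233/119$. In particular, [Z, Theorem 2] then yields an asymptotic formula for the tenth moment of $R$.

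**The method.** Each sum we study is one value of a function on the space of affine lattices in the plane. This function is a superposition of wave packets along a curve. For each arc of the curve, small elements of $SL_2(\mathbb R)\ltimes\mathbb R^2$ multiply its packets by polynomial phases, of degree 3 for lattice points and degree 4 for $\zeta$.

We decouple in these group variables and then remove them by the invariance of Haar measure. Each subarc has its own group elements, so the process can be repeated down to single packets. This gives square-root cancellation in $L^{12}$ and $L^{20}$ respectively, with suitable weights. Pointwise bounds follow by thickening an orbit of the diagonal group. No Farey dissection or second spacing estimate is needed. For Theorem 1 we also prove a fourteenth moment estimate.

Several ingredients have precedents. Iterating decoupling through rescalings goes back to Pramanik and Seeger [PS], and our weights are modelled on refined decoupling [GIOW]. The description of theta sums on a homogeneous space follows Marklof [M]. Thickened orbits are used in [FFT]. The external results we need are the decoupling theorem [BDG], Heath-Brown's derivative test [HB], Zhai's formula for $R$, and classical facts.

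## 2. Decoupling from invariance

Let $Z$ be large. All size parameters are at most $Z^{O(1)}$. Fix a small $\eta>0$ and put
$$\rho=\lceil Z^\eta\rceil,\qquad B=\rho^5.$$
Implied constants may depend on $\eta$ and on orders of differentiation. We write $U\lesssim V$ for $U\ll B^CV$ with $C$ absolute. Since $\eta$ is arbitrary, this loses only $Z^\varepsilon$.

A quantity is *negligible*, or $O(Z^{-\infty})$, if it is $O_K(Z^{-K})$ for all $K$. We write $e(x)=e^{2\pi ix}$, use the maximum norm for parameters $\alpha,\beta$, and fix a nonnegative $\omega\in C_c^\infty(0,1)$ with integral 1.

Let $k\in\{3,4\}$, $q\ge2$ and $\gamma(\tau)=(\tau,\dots,\tau^k)$. Divide $[0,1]$ into $\rho$ equal intervals $J$. Suppose $\widehat G_J$ is supported within $\rho^{-4}$ of $\gamma(J)$. The decoupling theorem states that
$$\Big\|\sum_JG_J\Big\|_{L^q(\mathbb R^k)}^q\ll D\Big(\sum_J\|G_J\|_q^2\Big)^{q/2},\qquad D=\rho^\eta\max\big(1,\rho^{(q-k(k+1))/2}\big).\tag{2}$$
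See [BDG] or [GLYZ] for $q=k(k+1)$. The other exponents follow by the usual interpolation.

**Lemma 3.** *Suppose $\int_0^1\sup_{|\beta|\le2}|\partial_\beta^ja(\tau,\beta)|\,d\tau\ll A$ for every multi-index $j$. Put $G_J(\alpha)=\int_Ja(\tau,\alpha/B)e(\alpha\cdot\gamma(\tau))\,d\tau$. Then*
$$\mathop{\rm avg}_{|\alpha|\le B}\Big|\sum_JG_J\Big|^q\ll D\Big(\sum_J\big(\mathop{\rm avg}_{|\alpha|\le2B}|G_J|^q\big)^{2/q}\Big)^{q/2}+O(Z^{-\infty}A^q).$$

*Proof.* Multiply $a$ by a smooth cutoff in $\beta$, equal to 1 for $|\beta|\le1$ and supported in $|\beta|<2$. Its Fourier transform in $\beta$ decays rapidly. By Hausdorff–Young, truncating that transform at radius $\rho$ causes a negligible error in $L^q$. The truncated $G_J$ has Fourier support within $\rho/B=\rho^{-4}$ of $\gamma(J)$, so (2) applies. ∎

**Definition.** Let $(\mathcal X,\mu)$ be a probability space and $I_0$ an interval. Consider jointly measurable functions $f_s:\mathcal X\to\mathbb C$ and $w_s:\mathcal X\to(0,\infty)$, for $s\in I_0$, with $|f_s|^2\ll w_s$. They form a *system of degree $k$* if the following holds. For every $I=[s_0,s_0+\ell]\subset I_0$ with $\ell\ge B^2$, there are measure-preserving maps $p\mapsto ph_\alpha$, for $\alpha\in\mathbb R^k$ with $|\alpha|\le2B$, such that for all $s\in I$:

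- **(S1)** $w_s(ph_\alpha)\asymp w_s(p)$.
- **(S2)** $f_s(ph_\alpha)=c(p,\alpha)\,e\big(\alpha\cdot\gamma(\frac{s-s_0}\ell)\big)\,a_{s,p}(\alpha/B)$, where $|c|=1$ and $\partial^ja_{s,p}\ll w_s(p)^{1/2}$ for all $j$.

Write $f_I=\int_If_s\,ds$ and $w_I=\int_Iw_s\,ds$.

**Proposition 4.** *Consider a system of degree $k$.*

(i) *For $q=k(k+1)$,*
$$\int|f_{I_0}|^q\,w_{I_0}^{1-q/2}\,d\mu\lesssim\int_{I_0}\|f_s\|_2^2\,ds+O\Big(Z^{-\infty}\!\int w_{I_0}\,d\mu\Big).$$

(ii) *If $k=3$, all $w_s$ equal one constant of size $Z^{O(1)}$, and $B^2\le\ell\le|I_0|$, then*
$$\|f_{I_0}\|_{14}^{14}\lesssim(|I_0|/\ell)^8\sup_{|J|\le\ell}\|f_J\|_{14}^{14}+O(Z^{-\infty}).$$

*Proof.* Divide an interval $I$ with $|I|\ge B^2$ into $\rho$ equal parts $J$. Fix $p$. By (S2), Lemma 3 applies to the functions $\overline{c(p,\alpha)}f_J(ph_\alpha)$, with $A^2=|I|\,w_I(p)$. Hölder's inequality gives, for $x_J\ge0$,
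$$\Big(\sum_Jx_J^2\Big)^{q/2}\le w_I(p)^{q/2-1}\sum_Jx_J^q\,w_J(p)^{1-q/2}.$$
Divide by $w_I(p)^{q/2-1}$, and use (S1) to move all weights from $p$ to $ph_\alpha$. Then integrate over $p$. Since $h_\alpha$ preserves $\mu$, the averages over $\alpha$ disappear:
$$\int|f_I|^qw_I^{1-q/2}\ll D\sum_J\int|f_J|^qw_J^{1-q/2}+O\Big(Z^{-\infty}\!\int w_I\Big).\tag{3}$$

For (i), we have $D=\rho^\eta$. Iterate (3) until $|J|<B^2$. There are $O(1/\eta)$ steps, so the total loss is $\lesssim1$. On the final intervals $|f_J|^2\ll|J|w_J$, whence
$$|f_J|^qw_J^{1-q/2}\lesssim|f_J|^2\lesssim\int_J|f_s|^2\,ds.$$
Integrating and summing over $J$ proves (i).

For (ii), take $q=14$, so that $D=\rho^{1+\eta}$. Then (3) gives $\|f_I\|_{14}^{14}\ll\rho^{8+\eta}\max_J\|f_J\|_{14}^{14}+O(Z^{-\infty})$. Iterate until $|J|\le\ell$. ∎

We need two more elementary lemmas.

**Lemma 5.** *If $\partial^jG\ll A$ on $[-1,1]^4$ for all $j$, then $|G(0)|\lesssim\int_{[-1,1]^4}|G|+O(Z^{-\infty}A)$.*

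*Proof.* Multiply $G$ by a smooth cutoff and apply Fourier inversion. Frequencies at most $B$ contribute $O(B^4\int|G|)$. The rest contribute $O(Z^{-\infty}A)$. ∎

**Lemma 6.** *For $U,Q\ge1$ and $d\in\mathbb R^2$ put*
$$\|d\|_\sigma=U|d_1e^{-\sigma}+d_2e^\sigma|+Q^{-1}|d_1e^{-\sigma}-d_2e^\sigma|.$$
*There is a function $\mathfrak h\ge0$ with $\int_{\mathbb R}\mathfrak h^2\ll(Q/U)\log^2(2Q)$ such that*
$$\max_{d\in\mathbb Z^2\setminus0}\|d\|_\sigma^{-1}\ll1+\mathfrak h(\sigma)\qquad\text{whenever }e^{|\sigma|}\ll U.$$

*Proof.* If $d_1d_2\ge0$, then $\|d\|_\sigma\ge Ue^{-|\sigma|}\gg1$. If $d_1d_2=-m<0$, then for some $\sigma_d$,
$$\|d\|_\sigma=2\sqrt m\,\big(U|\sinh(\sigma-\sigma_d)|+Q^{-1}\cosh(\sigma-\sigma_d)\big).$$
This is at least 1 when $m>Q^2$, and $\int\|d\|_\sigma^{-2}d\sigma\ll Q/(Um)$. Let $\mathfrak h^2$ be the sum of $\|d\|_\sigma^{-2}$ over $1\le-d_1d_2\le Q^2$. ∎

## 3. Proof of Theorem 2

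### 3.1. Theta functions

Let $G=SL_2(\mathbb R)\ltimes\mathbb R^2$ act affinely on the phase plane $(x,\xi)$. Let $\pi$ be its projective Schrödinger–Weil representation on $L^2(\mathbb R)$, generated by translations, modulations, dilations, multiplication by $e(cx^2)$, and the Fourier transform.

We use the following standard facts [F, Chapters 2 and 4]. For a real polynomial $\mathcal H(x,\xi)$ of degree at most 2, let $E(\mathcal H)=\exp(2\pi i\mathcal H^{\rm w})$, where $\mathcal H^{\rm w}$ is the Weyl quantization.

- Up to a unimodular scalar, $E(\mathcal H)=\pi(\exp\mathcal H)$. Here such polynomials modulo constants are identified with the Lie algebra of $G$.
- $\pi(g)^{-1}E(\mathcal H)\pi(g)=E(\mathcal H\circ g)$, and $E(\mathcal H+c)=e(c)E(\mathcal H)$.
- The map $\mathcal H\mapsto E(\mathcal H)\varphi$ is smooth into the Schwartz space $\mathcal S$. Its derivatives are bounded when $\mathcal H$ and $\varphi\in\mathcal S$ range over bounded sets.

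Put $\Theta\varphi=\sum_{m\in\mathbb Z}\varphi(m)$. This functional is invariant under integer translations and modulations, multiplication by $e(x^2)$, and the Fourier transform. These generate a subgroup $\Gamma$ of finite index in $SL_2(\mathbb Z)\ltimes\mathbb Z^2$. Let $\mathcal X=\Gamma\backslash G$, with its invariant probability measure.

Let $\operatorname{ht}(g)$ be the reciprocal of the length of the shortest nonzero vector of $g_{\rm lin}^{-1}\mathbb Z^2$. Since $\mu(\operatorname{ht}>y)\ll y^{-2}$, this function is integrable. For $\varphi$ in a bounded subset of $\mathcal S$,
$$|\Theta\pi(g)\varphi|^2\ll\operatorname{ht}(g).\tag{4}$$
To see this, note that $e(m^2/2)=e(m/2)$. Hence an element of $SL_2(\mathbb Z)$ changes $\Theta$ only by a unimodular scalar and a translation of the phase plane. We may therefore assume that $g_{\rm lin}^{-1}(0,1)$ is a shortest vector, of length $y\ll1$. The Iwasawa decomposition then gives $|\pi(g)\varphi(m)|=y^{-1/2}|\varphi'((m-x_0)/y)|$ with $\varphi'$ bounded in $\mathcal S$. Summing over $m$ proves (4).

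### 3.2. A system of degree four

Put $T=Z=t/2\pi$ and $n=(2T)^{1/3}$. For $s\in\mathbb R$ define
$$\varphi_s(x)=\sqrt n\,x^{-1/2+it}\,\omega\big(n\log(x/\sqrt T)-s\big)\qquad(x>0),$$
and $\varphi_s(x)=0$ for $x\le0$. These are wave packets along the hyperbola $x\xi=T$. Define elements of $G$ by
$$a_\sigma(x,\xi)=(e^\sigma x,e^{-\sigma}\xi),\qquad g_0(x,\xi)=\frac{(n^2+\xi+nx,\ n^2+\xi-nx)}{\sqrt{2n}},\qquad g_s=a_{s/n}g_0.$$
Taking $\pi(a_\sigma)\varphi(x)=e^{-\sigma/2}\varphi(e^{-\sigma}x)$, we have
$$\pi(a_{r/n})\varphi_s=e^{-itr/n}\varphi_{s+r}.\tag{5}$$

The functions $\pi(g_s)^{-1}\varphi_s$ are bounded in $\mathcal S$. By (5) it suffices to check $s=0$. We have $g_0(0)=(\sqrt T,\sqrt T)$, and the linear part of $g_0$ is
$$\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}\sqrt{n/2}&0\\0&\sqrt{2/n}\end{pmatrix}\begin{pmatrix}1&1/n\\0&1\end{pmatrix}.$$
The last factor is bounded. Undoing the translation and the first two factors turns $\varphi_0$ into a unimodular multiple of
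$$(1+\tfrac xn)^{-1/2}\,\omega\big(n\log(1+\tfrac xn)\big)\,e\Big(\tfrac{n^3}2\big(\log(1+\tfrac xn)-\tfrac xn+\tfrac{x^2}{2n^2}\big)\Big).$$
This has bounded support and bounded derivatives, as required.

Fix $\tau\in\mathbb R$. On a fundamental domain for $\Gamma$, with a measurable choice of the operators $\pi(g)$, set
$$f_s(g)=e(\tau s)\,\Theta\pi(g)\varphi_s,\qquad w_s(g)=\operatorname{ht}(gg_s),\qquad s\in I_0=[0,n/B].$$
By (4), $|f_s|^2\ll w_s$. We claim that this is a system of degree 4.

Let $I=[s_0,s_0+\ell]\subset I_0$ with $\ell\ge B^2$. Define affine functions $Y_1,Y_2$ by
$$Y_1\circ g_{s_0}=x/\ell,\qquad Y_2\circ g_{s_0}=2\xi/\ell^2.$$
With $\sigma=(s-s_0)/n$, direct calculation gives
$$g_{s_0}^{-1}g_s(x,\xi)=\Big(n\sinh\sigma+x\cosh\sigma+\tfrac\xi n\sinh\sigma,\ \ n^2(\cosh\sigma-1)+nx\sinh\sigma+\xi\cosh\sigma\Big).$$
So for $s\in I$, the function $Y_j\circ g_s$ equals $((s-s_0)/\ell)^j$ plus an affine function with coefficients $O(1/\ell+\ell^2/n^2)=O(1/B)$. Put
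$$\mathcal H_\alpha=\alpha_1Y_1+\alpha_2Y_2+\alpha_3Y_1Y_2+\alpha_4Y_2^2,\qquad h_\alpha=\exp\mathcal H_\alpha.$$
Then
$$\mathcal H_\alpha\circ g_s=\alpha\cdot\gamma\Big(\frac{s-s_0}\ell\Big)+\sum_{j=1}^4\frac{\alpha_j}BR_{j,s},$$
where the $R_{j,s}$ have degree at most 2 and bounded coefficients. Hence $g_s^{-1}h_\alpha g_s$ is bounded for $|\alpha|\le2B$, which gives (S1). Moreover
$$E(\mathcal H_\alpha)\varphi_s=e\Big(\alpha\cdot\gamma\big(\tfrac{s-s_0}\ell\big)\Big)\,\pi(g_s)\,E\Big(\sum_j\tfrac{\alpha_j}BR_{j,s}\Big)\pi(g_s)^{-1}\varphi_s.$$
Apply $\Theta\pi(g)$, and use (4) for each derivative in $\alpha/B$ of the function following $\pi(g_s)$. This gives (S2). The scalars arising from projectivity and from $\Gamma$ do not depend on $s$, so they go into $c(p,\alpha)$.

Write $f=f_{I_0}$ and $W=w_{I_0}$. Proposition 4(i) now gives, uniformly in $\tau$,
$$\int_{\mathcal X}|f|^{20}W^{-9}\,d\mu\lesssim n.\tag{6}$$

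### 3.3. The pointwise bound

Let $\Sigma$ be a unit interval on which $e^{|\sigma|}\ll T^{1/6}$. For $|\alpha|\le1$ put
$$k_\alpha=\exp\Big(\frac{\alpha_1x+\alpha_2\xi}{\sqrt T}+\frac{\alpha_3x^2+\alpha_4\xi^2}T\Big).$$
Composed with $g_s$ for $s\in I_0$, each of the four polynomials here has bounded coefficients. As above, it follows that $W(gk_\alpha)\asymp W(g)$, and Lemma 5 gives
$$|f(a_\sigma)|\lesssim\int_{|\alpha|\le1}|f(a_\sigma k_\alpha)|\,d\alpha+O(Z^{-\infty}).$$

The polynomials $x\xi,x,\xi,x^2,\xi^2$ form a basis of the Lie algebra. So $(\sigma,\alpha)\mapsto a_\sigma k_\alpha$ is a coordinate chart in which Haar measure is $\asymp T^{-3}d\sigma\,d\alpha$.

This chart injects into $\mathcal X$. Indeed, $a_\sigma k_\alpha k_{\alpha'}^{-1}a_{-\sigma'}$ has positive diagonal entries, off-diagonal entries $O(T^{-2/3})$, and translation part $O(T^{-1/3})$. If it lies in $\Gamma$, it is the identity. Hence (6) implies
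$$\int_\Sigma\int_{|\alpha|\le1}\big(|f|^{20}W^{-9}\big)(a_\sigma k_\alpha)\,d\alpha\,d\sigma\lesssim T^3n\asymp n^{10}.$$

The length of $(a_\sigma g_0)_{\rm lin}^{-1}d$ is comparable to $\|d\|_\sigma$ with $U=Q=\sqrt n$. So Lemma 6 gives $\int_\Sigma W(a_\sigma)\,d\sigma\lesssim n$. By Hölder's inequality,
$$\int_\Sigma|f(a_\sigma)|\,d\sigma\lesssim(n^{10})^{1/20}\,n^{9/20}=n^{19/20}.\tag{7}$$

Let $J\subset[-\frac n6\log T,0]$ be an interval of length at most $n/3B$, and put $c=1_J*1_{[0,1]}$. Then $\|\widehat c\|_1\ll\log T$. For all $r$ in an interval of length $n/2B$, the support of $c$ lies in $I_0+r$, and so
$$\int c(s)\,\Theta\varphi_s\,ds=\int\widehat c(\tau)\int_{I_0+r}e(\tau s)\,\Theta\varphi_s\,ds\,d\tau.$$
By (5), the inner integral has modulus $|f(a_{r/n})|$. Averaging over $r$ and using (7) bounds the left side by $\lesssim n^{19/20}$.

Sum over $\lesssim1$ intervals $J$ partitioning $[-\frac n6\log T,0]$, and divide by $\sqrt n$. The resulting weight on $m^{-1/2+it}$ is the indicator function of $[T^{1/3},T^{1/2}]$, except within a factor $1+O(1/n)$ of the endpoints. Those terms contribute $O(1)$. Thus
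$$\sum_{T^{1/3}<m\le T^{1/2}}m^{-1/2+it}\lesssim n^{9/20}\asymp T^{3/20}.$$
The classical exponent pair $(1/14,11/14)$ bounds the sum over $m\le T^{1/3}$ by $O(T^{1/7})$. Finally, the approximate functional equation gives $|\zeta(\frac12+it)|\le2|\sum_{m\le\sqrt T}m^{-1/2+it}|+O(1)$. This proves Theorem 2. ∎

## 4. Twelfth moments over lattices

Let $\mathcal X_N$ be the space of pairs $p=(\Lambda,\chi)$, where $\Lambda\subset\mathbb R^2$ is a lattice of covolume $1/N$ and $\chi$ is a character of $\Lambda$. Give it Haar probability measure. From now on we write
$$\Theta\varphi(p)=\sum_{v\in\Lambda}\chi(v)\varphi(v),$$
and $\Theta^*\varphi$ denotes the same sum over primitive vectors. For $h=(g,z)\in SL_2(\mathbb R)\times\mathbb R^2$, put $\varphi^h(v)=e(z\cdot v)\varphi(gv)$. Then $\Theta\varphi^h(p)=\Theta\varphi(ph)$ for a measure-preserving map $p\mapsto ph$, and likewise for $\Theta^*$.

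We use three facts.

- **(F1)** If $\varphi(0)=0$, then $\|\Theta\varphi\|_2^2$ and $\|\Theta^*\varphi\|_2^2$ are at most $N\|\varphi\|_2^2$. This follows from orthogonality of characters and Siegel's mean value theorem.
- **(F2)** A triangle of area $a$ with a vertex at 0 contains at most $2Na+1$ primitive vectors. Indeed, angularly consecutive primitive vectors span triangles of area at least $1/2N$.
- **(F3)** By Poisson summation, $\Theta\varphi(p)=N\sum_{\xi\in\mathcal L(p)}\widehat\varphi(\xi)$. Here $\mathcal L(p)$ is the affine lattice of all $\xi$ with $e(-\xi\cdot v)=\chi(v)$ on $\Lambda$.

Write $v=(x,y)$ and $u=y/x$. Let $F,N\ge1$ and $\delta=F^{-1/2}+N^{-1}$. We consider phases
$$\Phi(v)=Fx\,\phi(u),\qquad|\phi''|\asymp1,\qquad\phi^{(j)}\ll1,$$
with $\phi$ defined on a bounded interval. An amplitude $A(x,u)$ is *admissible* if it is supported where $x=1+O(1/B)$ and $u$ lies in that interval at distance $\gg1$ from its ends, and if
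$$\partial_x^i\partial_u^jA\ll B^i\delta^{-j}.$$

Two changes of variable preserve the measure. A linear form in the phase can be absorbed into $\chi$. The *rescaling* $(x,y)\mapsto(x,(y-u_0x)/r)$ takes $\mathcal X_N$ to $\mathcal X_{Nr}$.

For $\varphi=Ae(\Phi)$, define packets $\varphi_s=\omega(u/\delta-s)\varphi$, so that $\varphi=\int\varphi_s\,ds$. Put
$$\xi_s=\nabla\Phi(1,s\delta),\qquad e_1=(1,s\delta)/B,\qquad e_2=(0,\delta),$$
$$\nu_s(p)=\sum_{\xi\in\mathcal L(p)}\big(1+|(\xi-\xi_s)\cdot e_1|+|(\xi-\xi_s)\cdot e_2|\big)^{-100/\eta}.$$

**Proposition 7.** *Let $\varphi=Ae(\Phi)$ with $A$ admissible.*

(a) *We have $\|\Theta^*\varphi\|_{12}^{12}\lesssim N^6+N^{11}F^{-5/2}$.*

(b) *Suppose $B^{10}\le F\ll N^2$. Let $W=(N\delta)^2\int\nu_s^2\,ds$, where the integral is over the smallest interval containing all $s$ with $\varphi_s\ne0$. Then $\int|\Theta\varphi|^{12}W^{-5}\,d\mu\lesssim N$.*

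*Proof.* Divide the range of $s$ into $O(B)$ intervals $I_0$ of length at most $1/(B\delta)$. Let $I=[s_0,s_0+\ell]\subset I_0$ with $\ell\ge B^2$. After a shear and the removal of a linear form, we may assume $s_0=0$ and $\phi(0)=\phi'(0)=0$. These operations respect the definition of $\nu_s$. Put
$$c=\phi''(0)/2,\qquad L=\ell\delta\le1/B,\qquad T=FL^2\ge\ell^2.$$
Define
$$g(\lambda,\kappa)(x,y)=\big(\lambda^{-1}(x+\kappa y),\ \lambda y\big),$$
and let $h_\alpha=(g_\alpha,z_\alpha)$, where
$$g_\alpha=g\Big(1+\frac{\alpha_2}{3cT},\,-\frac{\alpha_3}{cTL}\Big),\qquad z_\alpha=\Big(0,\frac{\alpha_1}L\Big).$$

The map $g(\lambda,\kappa)$ changes $xu^2$ into $\lambda^3xu^2/(1+\kappa u)$. In the coordinates $(x,y/L)$ we have $g_\alpha=1+O(|\alpha|/T)$. Taylor's formula therefore gives, for $u\ll L$,
$$\Phi(g_\alpha v)+z_\alpha\cdot v-\Phi(v)=x\Big(\alpha\cdot\gamma(u/L)+O\big(L|\alpha|+|\alpha|^2/T\big)\Big),\tag{8}$$
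with $k=3$. The error term has bounded derivatives in $u/L$ and $\alpha/B$. The term $L|\alpha|$ is absent when $\phi$ is quadratic.

The map $g_\alpha$ changes $Bx$ by $O(B^2/T)$ and $u/\delta$ by $O(B/\ell)$. On a packet, $x\gamma(u/L)=\gamma(s/\ell)+O(1/B)$. Consequently
$$\varphi_s^{h_\alpha}=e\big(\alpha\cdot\gamma(s/\ell)\big)\,A_{s,\alpha}\,e(\Phi).\tag{9}$$
Here $A_{s,\alpha}$ is supported where $B(x-1)$ and $u/\delta-s$ are bounded. It has bounded derivatives in these two variables and in $\alpha/B$.

(a) By (9) and (F2), $f_s=\Theta^*\varphi_s$ and $w_s=(N\delta)^2$ form a system of degree 3. By (F1), $\|f_s\|_2^2\ll N\delta$. Proposition 4(i) gives $\|\Theta^*\varphi\|_{12}^{12}\lesssim N(N^2\delta)^5$, which is the stated bound.

(b) Take $f_s=\Theta\varphi_s$ and $w_s=(N\delta\nu_s)^2$. Now $\delta\asymp F^{-1/2}$. So $A_{s,\alpha}e(\Phi-\xi_s\cdot v)$ is a bump function with bounded derivatives in the basis $e_1,e_2$. Integration by parts and (F3) give $|f_s|^2\ll w_s$ and (S2).

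For (S1), note that $\xi\mapsto g_\alpha^{\mathsf T}\xi+z_\alpha$ maps $\mathcal L(ph_\alpha)$ onto $\mathcal L(p)$. In the basis $e_1,e_2$ we have $g_\alpha=1+O(1/B)$. Since $\xi_s=(O(T),O(T/L))$, we also have
$$g_\alpha^{\mathsf T}\xi_s+z_\alpha-\xi_s=\big(O(B),\,O(B/L)\big).$$
This vector has bounded scalar product with $e_1$ and $e_2$. Thus corresponding terms of $\nu_s(ph_\alpha)$ and $\nu_s(p)$ are comparable, which proves (S1).

Finally, averaging over translations and applying Siegel's theorem gives
$$\int\Big(\sum_{\xi\in\mathcal L(p)}\Omega(\xi)\Big)^2d\mu=N^{-2}\Big(\int\Omega\Big)^2+N^{-1}\int\Omega^2\qquad(\Omega\ge0).$$
Hence $\int W\ll Z^{O(1)}$, and the error term in Proposition 4(i) is negligible. That proposition and (F1) prove (b). ∎

## 5. A fourteenth moment

When the phase is large, square-root cancellation persists beyond the decoupling exponent 12.

**Proposition 8.** *Let $n\ge1$ and $T\ge n^{16/3}$. Let $\varphi=Ae(Txu^2)$ with $A$ admissible for $(F,N)=(T,n)$. Then $\|\Theta^*\varphi\|_{14}^{14}\lesssim n^7$ on $\mathcal X_n$.*

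*Proof.* If $n\le B^3$ this follows from (F2), so assume $n>B^3$.

For a set $\mathcal E$ of 14-tuples of vectors, let $m(\mathcal E)$ be the expected number of tuples in $\mathcal E$ that consist of primitive vectors of $\Lambda$ and satisfy $v_1+\dots+v_7=v_8+\dots+v_{14}$. The measure $m$ is $SL_2(\mathbb R)$-invariant. Put $P_j=\sum_i\pm x_iu_i^j$, with plus signs exactly for $i\le7$.

All tuples below satisfy $x_i=1+O(1/B)$ and $u_i\ll1$. By (F2), these tuples have total measure $O(n^{14})$. Set $T_0=n^{10/3}$.

**Step 1: a counting estimate.** We show that
$$m(\mathcal E)\lesssim n^8,\qquad\text{where }\mathcal E=\{P_2\ll T_0^{-1},\ P_3\ll T_0^{-1/2}\}.\tag{10}$$
Let $A_0\ge0$ be a fixed bump function of $B(x-1)$ and $u$, equal to 1 on the relevant region. For $\beta=(\beta_2,\beta_3)$, we claim that
$$\mathcal M(\beta):=\big\|\Theta^*\big(A_0\,e(x(\beta_2u^2+\beta_3u^3))\big)\big\|_{14}^{14}\lesssim n^8+n^{13}(1+|\beta|)^{-5/2}.\tag{11}$$
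For $|\beta|\le1$ this follows from (F1) and (F2). Suppose $|\beta|>1$. If the cubic has no inflection point within distance 1 of the support, use Proposition 7(a) and the pointwise bound $O(n)$.

Otherwise, decompose smoothly according to the distance $r$ from the inflection point. Here $r$ is dyadic and $r\ge r_0=\max(|\beta|^{-1/3},1/n)$. After rescaling, each piece has $N=nr$ and $F=|\beta|r^3$. By Proposition 7(a) and (F2), its fourteenth moment is
$$\lesssim(nr)^8+(nr)^{13}(|\beta|r^3)^{-5/2}\ll n^8+n^{13}|\beta|^{-5/2}.$$
The central piece has fourteenth moment $O((nr_0)^{13})$, by (F1) and (F2). This proves (11).

Using Fejér kernels and $A_0\ge0$, we conclude that
$$m(\mathcal E)\ll T_0^{-3/2}\int_{|\beta_2|\le T_0,\ |\beta_3|\le T_0^{1/2}}\mathcal M(\beta)\,d\beta\lesssim n^8+n^{13}T_0^{-3/2}\ll n^8.$$

**Step 2: tuples with $P_4$ large.** After splitting into $O(1)$ parts and shearing, we may assume $\varphi=\int_0^{1/\delta}\varphi_s\,ds$. Expanding the moment gives
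$$\|\Theta^*\varphi\|_{14}^{14}=\int\mathbf A\,e(TP_2)\,dm,$$
where $\mathbf A$ is a product of amplitudes and their conjugates. Let $\Omega\in C_c^\infty(\mathbb R)$ equal 1 on a large fixed interval about 0. Write
$$\mathbf A=\mathbf A'+\mathbf A'',\qquad\mathbf A'=\mathbf A\cdot\Omega\Big(B\sum_i\pm u_i^4\Big).$$
On the support of $\mathbf A''$ we have $|P_4|\ge2/B$.

In the integral of $\mathbf A''e(TP_2)$, apply $g(1+\beta_1/n,\beta_2T^{-1/2})$ to the tuple and average against $\omega(\beta_1)\omega(\beta_2)$. By invariance, the integral is unchanged. The amplitude has bounded derivatives in $\beta_1,\beta_2$, and the phase becomes
$$(1+\beta_1/n)^3\big(TP_2-\beta_2T^{1/2}P_3+O(1)\big).$$
The $O(1)$ term is a function of $\beta_2$ with bounded derivatives.

Integration by parts in $\beta_2$ shows that the average is negligible unless $|P_3|\le BT^{-1/2}$. Since $T/T_0\ge n^2$, integration by parts in $\beta_1$ then shows that it is negligible unless $|P_2|\le1/T_0$. So $\mathbf A''$ contributes $\ll m(\mathcal E_0)+O(Z^{-\infty})$, where
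$$\mathcal E_0=\{|P_2|\le T_0^{-1},\ |P_3|\le BT^{-1/2},\ |P_4|\ge1/B\}.$$

For $|\kappa|\le T_0^{-1/2}$, the shear $g(1,\kappa)$ acts by
$$P_2\mapsto P_2-\kappa P_3+O(\kappa^2),\qquad P_3\mapsto P_3-2\kappa P_4+O(\kappa^2).$$
It maps $\mathcal E_0$ into $\mathcal E$. Its image is disjoint from $\mathcal E_0$ when $|\kappa|\ge3B^2T^{-1/2}$. Thus $\mathcal E$ contains $\gg B^{-2}(T/T_0)^{1/2}$ disjoint translates of $\mathcal E_0$, all of the same measure. By (10),
$$m(\mathcal E_0)\lesssim(T_0/T)^{1/2}n^8\le n^7.$$

**Step 3: tuples with $P_4$ small.** By Fourier inversion, $\mathbf A'$ contributes
$$\int\widehat\Omega(\beta)\,\big\|\Theta^*\big(\varphi\,e(B\beta u^4)\big)\big\|_{14}^{14}\,d\beta.$$
The range $|\beta|>B$ is negligible. For $|\beta_0|\le B$, the factor $e(B\beta_0u^4)$ can be absorbed into the admissible amplitude. Since $\widehat\Omega$ decays rapidly, it suffices to bound
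$$\mathop{\rm avg}_{|\alpha_4|\le B}\big\|\Theta^*\big(\varphi\,e(\alpha_4u^4)\big)\big\|_{14}^{14}.\tag{12}$$

The phase is exactly quadratic, so (8) and (9) hold with $L=1$. The factor $e(\alpha_4u^4)$ supplies the fourth coordinate of the moment curve. Hence Lemma 3, with $k=4$ and $q=14\le20$, applies to
$$\alpha\longmapsto\Theta^*\big(\varphi\,e(\alpha_4u^4)\big)(ph_{(\alpha_1,\alpha_2,\alpha_3)}).$$
Apply Hölder's inequality and integrate over $p$. Then (12) is
$$\ll\rho^{7+\eta}\sup_{J,\ |\alpha_4|\le2B}\big\|\Theta^*\big(\varphi_J\,e(\alpha_4u^4)\big)\big\|_{14}^{14}+O(Z^{-\infty}),$$
where $\varphi_J=\int_J\varphi_s\,ds$ and $J$ runs over the $\rho$ equal parts of $[0,1/\delta]$.

Absorb $e(\alpha_4u^4)$ into the amplitude and rescale. The result is a function of the original type with parameters $(n/\rho,T/\rho^2)$, and these still satisfy the hypothesis.

We have shown that $n^{-7}\|\Theta^*\varphi\|_{14}^{14}$ is at most $O(\rho^\eta)$ times the corresponding quantity at the next scale, plus $O(B^C)$. After $O(1/\eta)$ steps we reach $n\le B^3$. The number of steps is bounded, so the admissibility constants stay bounded and the total loss is $\lesssim1$. ∎

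## 6. Proof of Theorem 1

### 6.1. Double exponential sums

Let $V$ be supported in $[1/2,2]$, with bounded derivatives. Let $\Sigma$ be an interval of length at most 1, and let $\chi$ be a character of $\mathbb Z^2$ with $\chi^4=1$. Put
$$S=\sum_{\substack{a,b\ge1\\ \frac12\log(b/a)\in\Sigma}}\chi(a,b)\,V\Big(\frac{\sqrt{ab}}H\Big)\,e\Big(\frac{F\sqrt{ab}}H\Big).$$

**Proposition 9.** *Suppose $1\le H\le F^{1/3}$.*

(a) *If $F\le H^4$, then $S\ll F^{1/6+\varepsilon}H^{7/6}$.*

(b) *If $F\ge H^4$, then $S\ll F^{17/140+\varepsilon}H^{48/35}$.*

*Proof.* Take $Z=F$. For (b), it suffices to treat the sum over coprime $a,b$. Indeed, the terms with greatest common divisor $d$ give such a sum with $H/d$ in place of $H$ and the same $F$, and $\sum d^{-48/35}$ converges.

Split $V$ into $O(B)$ pieces, and adjust $F$ and $H$ by bounded factors. We may then assume that $V$ is supported in $1+O(1/B)$, with $V^{(j)}\ll B^j$. Put $N=2H^2$. We may assume $N\ge B^{10}$, since otherwise the trivial bound suffices. We may also assume that the sum is nonempty, so that $e^{|\sigma|}\ll H$ on the unit neighbourhood $\Sigma'$ of $\Sigma$.

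Let $p_\sigma\in\mathcal X_N$ be the lattice of vectors
$$(x,y)=\frac1{2H}\big(be^{-\sigma}+ae^\sigma,\ be^{-\sigma}-ae^\sigma\big),\qquad a,b\in\mathbb Z,$$
with the character $\chi$. For $a,b>0$,
$$x\sqrt{1-u^2}=\sqrt{ab}/H,\qquad\operatorname{artanh}u=\tfrac12\log(b/a)-\sigma.$$
So our phase is $\Phi=Fx\sqrt{1-u^2}$.

Replace $1_\Sigma$ by its convolution $c$ with $\delta^{-1}\omega(\cdot/\delta)$. By (F2), this costs $O(N\delta+H)$ in case (a) and $O(1)$ in case (b). Both errors are acceptable. We have
$$c(\sigma_0)=\int\widehat{1_\Sigma}(\tau)\,\widehat\omega(\delta\tau)\,e(\tau\sigma_0)\,d\tau\cdot B\int_{\Sigma'}\omega\big(B(\sigma_0-\sigma)\big)\,d\sigma,$$
and $\int|\widehat{1_\Sigma}(\tau)|(1+|\delta\tau|)^{-1}d\tau\ll\log F$. It therefore suffices to bound $\int_{\Sigma'}|f(p_\sigma)|\,d\sigma$, where $f=\Theta(Ae(\Phi))$ in case (a), $f=\Theta^*(Ae(\Phi))$ in case (b), and
$$A=V\big(x\sqrt{1-u^2}\big)\,\omega(B\operatorname{artanh}u)\,(1+|\delta\tau|)\,\widehat\omega(\delta\tau)\,e(\tau\operatorname{artanh}u).$$
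This amplitude is admissible, uniformly in $\tau$, and is supported where $u\ll1/B$.

For $|\alpha|\le1$ let $k_\alpha=\big(g(1+\alpha_3/F,\alpha_4/F),(\alpha_1,\alpha_2)\big)$. The function $(Ae(\Phi))^{k_\alpha}$ has bounded derivatives in $\alpha$. Lemma 5 gives
$$|f(p_\sigma)|\lesssim\int_{|\alpha|\le1}|f(p_\sigma k_\alpha)|\,d\alpha+O(Z^{-\infty}).\tag{13}$$
We also have, for every $\Xi\ge0$,
$$\int_{\Sigma'}\int_{|\alpha|\le1}\Xi(p_\sigma k_\alpha)\,d\alpha\,d\sigma\ll NF^2\int\Xi\,d\mu.\tag{14}$$

To prove (14), note that $(\sigma,\alpha_3,\alpha_4)$ are coordinates on $SL_2(\mathbb R)$ in which Haar measure has density $\asymp F^{-2}$. Distinct triples give distinct lattices. Indeed, an integral change of basis between two of them has off-diagonal entries $O(H^2/F)=o(1)$ and positive diagonal entries, so it is the identity. The dual lattice has shortest vector $\gg He^{-|\sigma|}\gg1$. So $(\alpha_1,\alpha_2)$ maps with bounded multiplicity to the torus of characters, which has area $N$.

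**Case (a).** Let $W$ be as in Proposition 7(b). The argument for (S1) also shows that $W(pk_\alpha)\asymp W(p)$. We claim that
$$\int_{\Sigma'}W(p_\sigma)\,d\sigma\lesssim N.\tag{15}$$
Given this, (13), (14), Proposition 7(b) and Hölder's inequality yield
$$\int_{\Sigma'}|f(p_\sigma)|\,d\sigma\lesssim(NF^2\cdot N)^{1/12}N^{5/12}=F^{1/6}N^{7/12},$$
which proves (a).

A hyperbolic rotation shows that $\nu_s(p_\sigma)\asymp\nu_0(p_{\sigma+\operatorname{artanh}(s\delta)})$. So for (15) it suffices to prove $\int\nu_0(p_\sigma)^2d\sigma\lesssim1/(N\delta)$ over a bounded neighbourhood of $\Sigma'$.

The points of $\mathcal L(p_\sigma)$ have the form
$$\xi=\tfrac H4\big(d_1e^{-\sigma}+d_2e^\sigma,\ d_2e^\sigma-d_1e^{-\sigma}\big),\qquad d\in\mathbb Z^2.$$
Let $\nu(\sigma)$ count those $d$ for which $|\xi_1-F|+\delta|\xi_2|\le B^2$. Then $\nu_0(p_\sigma)\ll\nu(\sigma)+Z^{-10}$.

Each counted $d$ satisfies
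$$\tfrac14H^2d_1d_2=\xi_1^2-\xi_2^2=F^2+O(B^4F).$$
By the divisor bound there are $\lesssim F/N$ such $d$ in total. Since $d\xi_2/d\sigma=\xi_1\gg F$, each is counted for a set of $\sigma$ of measure $\lesssim1/(\delta F)$. Hence $\int\nu\lesssim1/(N\delta)$.

Differences of vectors counted by $\nu(\sigma)$ satisfy $\|d\|_\sigma\ll B^2$, in the norm of Lemma 6 with $U=H$ and $Q=1/(H\delta)$. The unit ball of this norm has area $\asymp Q/U\asymp1/(N\delta)\ll1$. By Minkowski's second theorem and Lemma 6, $\nu\lesssim1+\mathfrak h$. Thus $\nu^2\lesssim\nu+\mathfrak h^2$, and both terms have integral $\lesssim1/(N\delta)$. This proves (15).

**Case (b).** The trivial bound $O(N)$ suffices if $F>N^{8/3}$, so assume $F\le N^{8/3}$. Put $n=(F/2N^2)^{3/10}$. Then
$$1\ll n\le N^{1/5},\qquad F(n/N)^4\le1,\qquad\delta\asymp1/N.$$
Apply Proposition 4(ii), with $\ell=\max(n,B^2)$, to the system constructed for Proposition 7(a). We claim that $\|f_J\|_{14}^{14}\lesssim n^7$ whenever $|J|\le\ell$. This follows from (F2) if $n\le B^2$.

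If $n>B^2$, apply a hyperbolic rotation through an angle $O(1/B)$ to move the support to $u\ll n/N$. This preserves $\Phi$ and admissibility. On the new support,
$$\Phi=Fx-\tfrac12Fxu^2+O(Fu^4).$$
Absorb the first term into $\chi$ and the last into the amplitude. Rescaling by $n/N$ and conjugating gives the situation of Proposition 8, with $T=\frac12F(n/N)^2=n^{16/3}$. This proves the claim.

It follows that $\|f\|_{14}^{14}\lesssim(N/n)^8n^7=N^8/n$. By (13) and (14),
$$\int_{\Sigma'}|f(p_\sigma)|\,d\sigma\lesssim(F^2N^9/n)^{1/14}\asymp F^{17/140}N^{24/35},$$
which proves (b). ∎

### 6.2. Sawtooth sums

Let $\psi(y)=y-\lfloor y\rfloor-\frac12$ and $\vartheta=1233/3980$.

**Proposition 10.** *For $\alpha,\beta\in\frac14\mathbb Z$ and every interval $I\subset(0,2\sqrt X]$,*
$$\sum_{m\in I\cap(\mathbb Z+\alpha)}\psi\Big(\frac Xm+\beta\Big)\ll X^{\vartheta+\varepsilon}.$$

*Proof.* We may assume $I\subset[Y,2Y]$ with $Y\ge X^\vartheta$. Put $M=\sqrt X$ and $K=YX^{-\vartheta}$. Since $\psi(y+v)\le\psi(y)+v$ for $v\ge0$,
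$$\int\psi(y+v/K)\,\omega(v)\,dv-\frac1K\le\psi(y)\le\int\psi(y-v/K)\,\omega(v)\,dv+\frac1K.$$
Expanding in Fourier series, it is enough to bound
$$\sum_{a\ge1}\frac{\widehat\omega(\pm a/K)}a\,e(a\beta)\sum_me(aX/m).$$
Apply van der Corput's $B$-process [GK, Lemma 3.6] to the inner sum. Up to a constant factor and an error $O(X^{1/4+\varepsilon})$, we obtain
$$M^{1/2}\sum_{a,b\ge1}\frac{\widehat\omega(\pm a/K)}{(ab)^{3/4}}\,e(a\beta-b\alpha)\,e(2M\sqrt{ab}),$$
summed over the pairs with $Me^{-\sigma}\in I$, where $\sigma=\frac12\log(b/a)$.

Decompose smoothly into ranges $\sqrt{ab}\asymp H$. Since $a/K\asymp HM^{2\vartheta-1}$, the ranges $H>M^{2/5}$ are negligible. Partial summation in $\sigma$ bounds each remaining range by $M^{1/2}H^{-3/2}\sup|S|$, where $S$ runs over sums as in §6.1 with $F=2MH$. We omit factors $M^\varepsilon$ in the three cases below.

*If $H\ge(2M)^{1/3}$*, Proposition 9(a) gives $M^{2/3}H^{-1/6}\le M^{11/18}<M^{2\vartheta}$.

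*If $M^{51/199}\le H\le(2M)^{1/3}$*, Proposition 9(b) gives
$$M^{87/140}H^{-1/140}\le M^{1233/1990}=M^{2\vartheta}.$$

*If $H\le M^{51/199}$*, we use [HB, Theorem 1] with $k=6$. It states that if $|\phi^{(6)}|\asymp\lambda$ on an interval of length at most $L$, then
$$\sum_be(\phi(b))\ll L^{1+\varepsilon}\big(\lambda^{1/30}+L^{-1/30}+L^{-1/15}\lambda^{-1/90}\big).$$
For fixed $a$, we have $L\asymp He^\sigma\gg H$ and $\lambda\asymp F/L^6$. There are $O(H^2/L)$ values of $a$, and $F\ge H^3$. Hence
$$S\ll H^2\big((M/H^5)^{1/30}+H^{-1/30}\big).$$
This range therefore contributes
$$\ll M^{8/15}H^{1/3}+M^{1/2}H^{7/15}\ll M^{1/2+119/995}=M^{2\vartheta}.\qquad∎$$

### 6.3. Conclusion

The hyperbola method gives $\Delta(X)=-2\sum_{m\le\sqrt X}\psi(X/m)+O(1)$. It also expresses $P(X)$, up to $O(1)$, as a fixed linear combination of four sums as in Proposition 10, with $X/4$ in place of $X$; see [GK, proof of Theorem 4.8]. This proves the first two bounds in (1).

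Finally, [Z, Lemma 3.1] states that
$$R(2\pi X)=-\frac4{2^l(l-1)!}\sum_{m\le\sqrt X}m(X-m^2)^{l-1}\,\psi\Big(\frac X{2m}-\frac m2-\frac l2\Big)+O(X^{l-1/2}).$$
Separate the two parities of $m$ and use $m/2$ as the variable of summation. The weight has size and total variation $O(X^{l-1/2})$. Proposition 10, with $X/4$ in place of $X$, and partial summation give $R(2\pi X)\ll X^{l-1/2+\vartheta+\varepsilon}$. This completes the proof of Theorem 1. ∎
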